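# Termination of log canonical threefold flips in positive and mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every minimal model program for a projective log canonical threefold pair over a field of characteristic $p>3$ terminates. The field may be imperfect, and the pair need not be pseudo-effective or $\mathbb Q$-factorial. The same proof works over excellent bases of any dimension without residue characteristics $2,3,5$. In particular it removes the hypothesis that the base has positive dimension from Stigant's termination theorem. No classification of terminal singularities is used.

## 1. Introduction

Throughout, $R$ is an excellent domain of finite dimension with a dualizing complex, and $T$ is a quasi-projective $R$-scheme. A *threefold* is a normal integral quasi-projective $R$-scheme of absolute dimension three. Boundaries have real coefficients.

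Let $(X,B)$ be a threefold pair, projective over $T$. A *step* is a diagram
$$X\xrightarrow{\ \phi\ }Z\xleftarrow{\ \phi^+}X^+$$
of birational $T$-morphisms of threefolds projective over $T$ such that:

- $\phi$ is not an isomorphism, and $-(K_X+B)$ is $\phi$-ample;
- $\phi^+$ is small (possibly an isomorphism), and $K_{X^+}+B^+$ is $\phi^+$-ample, where $B^+$ is the push-forward of $B$.

The step is a *flip* if $\phi$ is small. There is no condition on relative Picard numbers.

**Theorem A.** *Assume one of the following:*

1. *no residue field of $R$ has characteristic $2$, $3$ or $5$;*
2. *$R$ is a field or a Dedekind domain, and no residue field of $R$ has characteristic $2$ or $3$.*

*Let $(X,B)$ be a log canonical threefold pair, projective over $T$. Then there is no infinite sequence of steps starting from $(X,B)$.*

*In particular, every sequence of log canonical flips of projective threefolds over any field of characteristic $p>3$ terminates.*

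The restrictions on the characteristic enter only through the existence of contractions and flips, in the following form.

> **(CF)** Let $V\to Z$ be a projective birational morphism of threefolds, and let $(V,\Delta)$ be $\mathbb Q$-factorial and klt with $\Delta$ rational. Then every $(K_V+\Delta)$-negative extremal ray of $\overline{NE}(V/Z)$ has a contraction. If the contraction is small, its flip exists.

As usual, the target of a contraction is projective over $Z$, and $\mathbb Q$-divisors that vanish on the ray descend up to $\mathbb Q$-linear equivalence.

**Theorem B.** *The conclusion of Theorem A holds for every $R$ that satisfies* (CF).

Theorem B implies Theorem A, because (CF) follows from the cone theorem, the base point free theorem and the existence of flips. In case (1) these are [BMP, Theorems G, H, I and §9]. In case (2) they are [XX, Theorems 1.2, 1.4, 1.5], which build on [HW]; a variety over a field $\kappa$ is a variety over $\kappa[t]$ via $t\mapsto0$. These results require a base of positive dimension. In (CF) the base $Z$ has dimension three, even when $R$ is a field. In residue characteristics $2$ and $3$ our result remains conditional on (CF).

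### Previous results

For varieties in characteristic zero, termination of threefold flips is due to Shokurov [Sh1, Sh2] and Kawamata [Ka]. Kawamata's proof rests on the classification of terminal singularities. The recent termination results in higher dimensions [Ha, OAI] also concern characteristic zero.

Over bases of positive dimension without residue characteristics $2,3,5$, termination for pseudo-effective $\mathbb Q$-factorial dlt pairs is [BMP, Theorem G]. Stigant [St, Theorem 1.1] removed pseudo-effectivity in his mixed characteristic setting, still assuming that the image of $X$ in $T$ has positive dimension. Xie and Xue [XX, Theorem 1.6] allow residue characteristic $5$ over Dedekind bases when $X_{\mathbb Q}\ne\emptyset$.

Over fields of characteristic $p$, the best results I know are these.

- Over a perfect field with $p>3$, *some* minimal model program terminates [BW, HNT, HW].
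- Over an algebraically closed field with $p>3$, every program terminates if $K_X+B$ is *pseudo-effective* [Wa, Xu].
- Minimal models over imperfect fields with $p>5$ are constructed in [DW].

Termination of all flips in purely positive characteristic is recorded as unknown in [BMP, after Theorem G].

### What is new

Theorem A covers arbitrary sequences of flips of non-pseudo-effective pairs over a field. To my knowledge this is new already for $\mathbb Q$-factorial klt pairs over algebraically closed fields of any characteristic $p>3$. Stigant's method confines the flips to the preimage of a divisor on the base, so it does not apply there. The passage from klt to log canonical pairs is standard.

### The method

We count divisors of log discrepancy less than a threshold $\theta\le2$ over a terminal model $Y\to X$. There are usually infinitely many. Following Alexeev, Hacon and Kawamata [AHK], we subtract the "echoes" of the boundary and add Picard numbers of its components. We use no weights, so the count is an integer. The cost is that curves along which the boundary has several branches can contribute negatively, and there is no evident lower bound.

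The main point is Theorem 5.1, which supplies this bound. It shows that any excess of branches is compensated by divisors of log discrepancy $2$ over the singular points of $Y$. These divisors come from small $\mathbb Q$-factorializations of étale neighbourhoods.

## 2. Preliminaries

We write $a(E,X,B)$ for the **log** discrepancy. A pair is *terminal* if it is klt and $a(E,X,B)>1$ for every exceptional divisor $E$ over $X$. All resolutions are projective. From now on we assume (CF).

### 2.1. Standard facts

**(F1)** Log resolutions of threefolds exist, and the negativity lemma holds ([CP, CJS]; see [BMP, §2]). A klt pair has a log resolution on which the components of the crepant boundary with positive coefficient are disjoint [KM, Proposition 2.36].

**(F2)** Log discrepancies do not decrease in a step. They increase strictly for divisors whose centre lies in the exceptional locus of $\phi$ or of $\phi^+$ [KM, Lemma 3.38].

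**(F3)** For a projective morphism $V\to Z$ of Noetherian schemes, $N^1(V/Z)$ is finite-dimensional [Ke, Theorem 3.6].

**(F4)** Let $\eta$ be a point of codimension two on a pair $(X,B)$. All divisors centred at $\eta$ have log discrepancy $>1$ if and only if $X$ is regular at $\eta$ and $\operatorname{mult}_\eta B<1$ [Ko, Theorem 2.29]. So a terminal threefold has finitely many non-regular points, all of codimension three.

**(F5)** If $W\to Y$ is a projective birational morphism of threefolds and $Y$ is $\mathbb Q$-factorial, the exceptional locus is the support of an effective relatively anti-ample divisor [KM, Lemma 2.62].

**(F6)** (Special termination.) In a minimal model program for a $\mathbb Q$-factorial dlt threefold pair $(V,\Delta)$ projective over $T$, the flipping and flipped loci are eventually disjoint from the transforms of $\lfloor\Delta\rfloor$ ([BMP, Theorem 9.7], following [Fu]).

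Condition (CF) also provides the steps of a program over $Z$ for a $\mathbb Q$-factorial dlt pair $(V,\Delta)$ with real boundary. Indeed, a $(K_V+\Delta)$-negative extremal ray is also negative for a nearby rational klt boundary $\Delta'\le\Delta$. These steps preserve $\mathbb Q$-factoriality and the dlt property.

### 2.2. Vertical cycles

For a projective birational morphism $g\colon V\to X$ of threefolds, the dimension formula reads
$$\operatorname{codim}v+\operatorname{trdeg}_{k(g(v))}k(v)=\operatorname{codim}g(v).$$
Points of codimension three are closed. Over a general base other points can be closed too, so we describe points by their codimension.

For any projective morphism $V\to X$ to a threefold, a *vertical curve* is an integral curve in the fibre over a point $x$ of codimension three. Degrees on it are taken over $k(x)$. Let $\mathcal C(V/X)$ be the $\mathbb Q$-vector space with these curves as a basis.

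For $g$ birational as above, a codimension two point of $V$ is either the generic point of a vertical curve or lies over a point of codimension two. We call it *vertical* or *horizontal* accordingly. If $g$ is small, its exceptional locus is a finite union of vertical curves.

Let $\Sigma$ be a normal integral scheme, projective and birational over a prime divisor of such a $V$. Mumford's pull-back to a resolution of $\Sigma$ defines an intersection form on $\mathcal C(\Sigma/X)$. Write $\operatorname{Rad}(\Sigma/X)$ for its radical and $r(\Sigma/X)$ for its rank. The rank is finite by (F3).

Let $\Sigma'\to\Sigma$ be projective and birational with $\Sigma'$ normal. Then $\mathcal C(\Sigma'/X)$ is the orthogonal sum of the pull-back of $\mathcal C(\Sigma/X)$ and the span of the exceptional curves. The latter is negative definite [Ko, Theorem 10.1]. Hence
$$r(\Sigma'/X)=r(\Sigma/X)+\#\{\text{exceptional curves of }\Sigma'\to\Sigma\}.\tag{2.1}$$

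### 2.3. Four elementary lemmas

Let $S$ be a prime divisor on a threefold $Y$. Let $\xi\in S$ have codimension two in $Y$, with $Y$ and $S$ regular at $\xi$. Blow up $\xi$ in $\operatorname{Spec}\mathcal O_{Y,\xi}$, and then repeatedly blow up the point over $\xi$ on the strict transform of $S$. The resulting divisors $E_1(\xi),E_2(\xi),\dots$ are the *echoes* of $S$ at $\xi$. They satisfy
$$a(E_k(\xi),Y,bS)=1+k(1-b).$$

**Lemma 2.1.** *Let $Y$ be regular and $\Delta=\sum b_jS_j$, where $0\le b_j<1$ and $\sum S_j$ is regular. Every exceptional divisor $E$ with $a(E,Y,\Delta)<2$ is an echo of some $S_j$. In particular $(Y,\Delta)$ is terminal.*

*Proof.* Suppose the centre has codimension three. Choose regular parameters $x_1,x_2,x_3$ with $\Delta\le\operatorname{div}x_1$ locally. Since $(Y,\operatorname{div}x_1x_2x_3)$ is log canonical there, $a(E,Y,\Delta)\ge\operatorname{ord}_E(x_2x_3)\ge2$.

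If the centre has codimension two, localize there. We reach $E$ by repeatedly blowing up its centre. As long as the centre lies on the strict transform of $\sum S_j$, we obtain echoes. If it leaves this strict transform, the crepant boundary is $\le0$ near it, and so $a(E,Y,\Delta)\ge2$. ∎

**Lemma 2.2.** *Let $(Y,\Delta)$ be terminal and let $\Xi\subset Y$ be closed of codimension at least two. Only finitely many divisors $E$ with centre in $\Xi$ have $a(E,Y,\Delta)<2$.*

*Proof.* Take a log resolution $\pi\colon W\to Y$ on which the strict transform $\Delta'$ has regular support. The crepant boundary is $\le\Delta'$, so $a(E,W,\Delta')<2$. By Lemma 2.1, $E$ is either a $\pi$-exceptional divisor on $W$ or an echo $E_k(\xi)$. In the second case $k$ is bounded and $\xi$ is a generic point of $\operatorname{Supp}\Delta'\cap\pi^{-1}(\Xi)$. ∎

**Lemma 2.3.** *In any sequence of steps $X_0\dashrightarrow X_1\dashrightarrow\cdots$, all but finitely many are flips.*

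*Proof.* Fix a resolution $W$ of $X_0$. Let $G\equiv_T0$ be a combination of divisors contracted by $W\dashrightarrow X_n$. Its pull-back to a common resolution is exceptional and numerically trivial over $X_n$, so $G=0$. Thus at most $\dim N^1(W/T)$ divisors are ever contracted. ∎

**Lemma 2.4.** *Let $W\to U$ be a resolution of a terminal threefold. A $K_W$-program over $U$ terminates, and all its models are $\mathbb Q$-factorial and terminal. The last model is small over $U$, and equals $U$ if $U$ is $\mathbb Q$-factorial.*

*Proof.* The models are terminal by (F2). Termination is Shokurov's argument. On each model, the number of exceptional divisors of log discrepancy $<2$ is finite by Lemmas 2.1 and 2.2. It drops at each flip, because blowing up the generic point of a flipped curve gives log discrepancy exactly $2$, by (F4). Together with Lemma 2.3 this gives termination.

The relative canonical divisor of $W\to U$ has positive coefficient on every exceptional divisor. So the negativity lemma shows that all of them are contracted. The last assertion is (F5). ∎

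## 3. A rigidity lemma

The following lemma is an elementary substitute for purity of weights on the exceptional fibre of a resolution.

**Lemma 3.1.** *Let $g\colon W\to X$ be a resolution of a threefold, and let $\sum D_j$ be a simple normal crossing divisor on $W$. Suppose that $H=-\sum\alpha_jD_j$ is $g$-ample for some rational $\alpha_j>0$. Let $\gamma_j\in\mathcal C(D_j/X)$ satisfy $\sum\gamma_j=0$ as a cycle on $W$. If $(\gamma_j^2)_{D_j}=0$ for every $j$, then every $\gamma_j$ is zero.*

*Proof.* A vertical curve lies on at most two of the $D_j$. If it lies on only one, its coefficient in the corresponding $\gamma_j$ is zero.

If a vertical curve $C$ lies on $D_j$ and $D_k$, it is a connected component of $D_j\cap D_k$. Write its coefficient in $\gamma_j$ as $\alpha_j\alpha_kc_{jk}(C)$, so that $c_{kj}=-c_{jk}$. Extend $c_{jk}$ by zero to a locally constant function on $D_j\cap D_k$. For such a curve,
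$$(C^2)_{D_j}=D_k\cdot C,\qquad(\alpha_jD_j+\alpha_kD_k)\cdot C=-H\cdot C-\sum_{l\ne j,k}\ \sum_{t\in C\cap D_l}\alpha_l\deg t.$$

Distinct double curves on $D_j$ meet transversally, exactly at triple points. Sum over the vertical double curves $C\subset D_j\cap D_k$ and the triple points $t\in D_j\cap D_k\cap D_l$, each taken once. This gives
$$\begin{aligned}\sum_j\frac{\gamma_j^2}{\alpha_j}&=\sum_C\alpha_j\alpha_kc_{jk}^2\,(\alpha_jD_j+\alpha_kD_k)\cdot C+2\sum_t\alpha_j\alpha_k\alpha_l\,(c_{jk}c_{jl}+c_{kj}c_{kl}+c_{lj}c_{lk})\deg t\\&=-\sum_C\alpha_j\alpha_kc_{jk}^2\,(H\cdot C)-\sum_t\alpha_j\alpha_k\alpha_l\,(c_{jk}+c_{kl}+c_{lj})^2\deg t.\end{aligned}$$
The left side is zero and $H\cdot C>0$. So all $c_{jk}(C)$ vanish. ∎

## 4. Cycles over a terminal point

In this section $Y$ is a $\mathbb Q$-factorial terminal threefold and $\pi\colon W\to Y$ is a log resolution.

**Lemma 4.1.** $R^2\pi_*\mathcal O_W=0$.

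*Proof.* For a threefold $V$, let $\mathcal H_V^q$ be the $q$-th direct image of the structure sheaf of a resolution. Higher direct images of the structure sheaf vanish for projective birational morphisms of regular excellent schemes [CR, Theorem 1.1]. So $\mathcal H^q_V$ does not depend on the resolution, and for $q>0$ it is supported on the non-regular locus.

Let $g\colon V\to Z$ be a projective birational morphism of threefolds with $V$ terminal. Then $R^sg_*\mathcal H^q_V=0$ if $s,q>0$, by (F4). It also vanishes if $s\ge3$. The Leray spectral sequence gives an exact sequence
$$R^2g_*\mathcal O_V\to\mathcal H^2_Z\to g_*\mathcal H^2_V\to0.$$
Hence, if $R^2g_*\mathcal O_V=0$, then $\mathcal H_V^2=0$ if and only if $\mathcal H^2_Z=0$.

By Lemma 2.4, a $K_W$-program leads from $W$ to $Y$ through terminal models. It therefore suffices to prove $R^2g_*\mathcal O_V=0$ for its divisorial contractions and for both sides of its flips. This is clear when the fibres have dimension at most one.

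In the remaining case, $g$ contracts a prime divisor $F$ to a point of codimension three, and $-K_V$ and $-F$ are $g$-ample. For $m\ge0$ put
$$\mathcal Q_m=\mathcal O_V(-mF)/\mathcal O_V(-(m+1)F).$$
The group $H^2(F,\mathcal Q_m)$ is dual to $\operatorname{Hom}(\mathcal Q_m,\omega_F)$. Since $\omega_F$ is torsion-free, a nonzero homomorphism gives a nonzero section of $\mathcal O_V(K_V+(m+1)F)|_F$ away from the finitely many non-regular points of $V$. A power of this section extends to a nonzero section of an anti-ample line bundle on the normalization of $F$. This is impossible, so $H^2(F,\mathcal Q_m)=0$ for all $m\ge0$.

By Serre vanishing, $R^2g_*\mathcal O_V(-mF)=0$ for large divisible $m$. Descending induction on $m$ gives $R^2g_*\mathcal O_V=0$. ∎

Fix a point $y\in Y$ of codimension three. Let $\kappa=k(y)$, let $P$ be the scheme-theoretic fibre of $\pi$ over $y$, and let $\mathcal C_y$ be the $\mathbb Q$-vector space with basis the integral curves in $P$. The two-dimensional components of $P$, with reduced structure, are exceptional divisors. So they are regular projective surfaces over $\kappa$.

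A *neighbourhood* of $y$ will mean an étale morphism $(U,u)\to(Y,y)$ with $U$ affine and connected and $k(u)=\kappa$. The fibre of $W_U=W\times_YU$ over $u$ is again $P$.

**Lemma 4.2.** *Let $\lambda\colon\mathcal C_y\to\mathbb Q$ be linear. Suppose that, for each two-dimensional component $F$ of $P$, it vanishes on the cycles on $F$ that are numerically trivial on $F$. Then there are a neighbourhood $U$ and a $\mathbb Q$-divisor $L$ on $W_U$ with $L\cdot C=\lambda(C)$ for all curves $C\subset P$.*

*Proof.* We may assume $\dim P>0$. Let $I=\mathfrak m_y\mathcal O_W$. By Lemma 4.1 and $R^3\pi_*=0$, the functor $R^2\pi_*$ kills every coherent sheaf that is generated by global sections locally over $Y$. Thus
$$H^2(P',\mathcal O_{P'})=0\ \text{ for all closed subschemes }P'\subset P,\qquad H^2(P,I^n/I^{n+1})=0.\tag{4.1}$$

Let $P'\subset P$ be a closed subscheme whose support is a union of irreducible components of $P$. We show that $\lambda$ is represented on $P'$ by an element of $\operatorname{Pic}(P')\otimes\mathbb Q$, by induction on the number of components.

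*One component.* Put $F=P'_{\rm red}$. If $F$ is a curve, take a rational multiple of an ample line bundle. If $F$ is a surface, the hypothesis says that $\lambda$ is represented on $F$. It remains to extend a power of any line bundle from $F$ to $P'$.

If $\operatorname{char}\kappa>0$, this is possible because a power of the Frobenius of $P'$ factors through $F$.

If $\operatorname{char}\kappa=0$, then $F$ is smooth and $H^1(\mathcal O_{P'})\to H^1(\mathcal O_F)$ is onto. Indeed, by the Lefschetz principle we can check this over $\mathbb C$, where the surjection $H^1(F,\mathbb C)\to H^1(\mathcal O_F)$ of Hodge theory factors through it. By (4.1), the nilradical $\mathcal N$ of $\mathcal O_{P'}$ therefore has $H^2(\mathcal N)=0$. The exponential identifies $\mathcal N$ with $1+\mathcal N$, so $\operatorname{Pic}P'\to\operatorname{Pic}F$ is onto.

*Several components.* Using primary decomposition, write $P'$ as a scheme-theoretic union $P_1\cup P_2$, where the $P_i$ are supported on complementary nonempty sets of components. The scheme $\Gamma=P_1\cap P_2$ has dimension at most one. By induction, there are line bundles $L_i$ on $P_i$ representing the same positive multiple of $\lambda$. Then $N=L_1|_\Gamma\otimes L_2^{-1}|_\Gamma$ is numerically trivial, so some positive power $N^a$ lies in $\mathbf{Pic}^0_\Gamma$.

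The Picard scheme of a proper $\kappa$-scheme has tangent space $H^1(\mathcal O)$, and it is smooth when $H^2(\mathcal O)=0$ [BLR, §§8.2, 8.4]. Consider the exact sequence
$$0\to\mathcal O_{P'}\to\mathcal O_{P_1}\oplus\mathcal O_{P_2}\to\mathcal O_\Gamma\to0.$$
Together with (4.1), it shows that the difference map
$$\mathbf{Pic}^0_{P_1}\times\mathbf{Pic}^0_{P_2}\to\mathbf{Pic}^0_\Gamma$$
is a homomorphism of smooth connected groups that is onto on tangent spaces. It is therefore smooth and surjective, and hence onto on points over a separable closure of $\kappa$.

So over some finite separable extension of $\kappa$ we have $N^a\cong M_1|_\Gamma\otimes M_2^{-1}|_\Gamma$, with $M_i$ numerically trivial on $P_i$. Taking norms and replacing $a$ by a multiple, we get such an isomorphism over $\kappa$. The bundles $L_i^a\otimes M_i^{-1}$ now have isomorphic restrictions to $\Gamma$, so they glue to a line bundle on $P'$. This completes the induction.

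*Extension to a neighbourhood.* We have found a line bundle on $P$ representing a positive multiple of $\lambda$. By (4.1) it lifts compatibly to all the thickenings defined by the $I^n$. By Grothendieck's existence theorem it lifts to $W\times_Y\operatorname{Spec}\widehat{\mathcal O}_{Y,y}$. This lift is defined over a finitely generated $\mathcal O_{Y,y}$-algebra. Artin–Popescu approximation [Stacks, Tag 07QZ] then gives a line bundle on some $W_U$ with the same restriction to $P$. ∎

Define two subspaces of $\mathcal C_y$.

- $\mathcal C_y^0$ consists of the cycles $\gamma$ with $F\cdot\gamma=0$ for every prime divisor $F$ of $W$ contained in $P$.
- $\mathcal R_y$ is the sum of the spaces $\operatorname{Rad}(D/Y)\cap\mathcal C_y$, where $D$ runs over all $\pi$-exceptional prime divisors.

We have $\mathcal R_y\subset\mathcal C^0_y$. Indeed, if $F\ne D$, then $F|_D$ is a sum of curves over $y$. If $F=D$, then $\operatorname{Rad}(D/Y)$ consists of numerically trivial cycles.

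Let $e(y)$ be the number of divisors $E$ over $Y$ with centre $y$ such that
$$a(E,Y,0)=2,\qquad\operatorname{ord}_E(G)\ge1\ \text{ for every prime divisor }G\subset Y\text{ through }y.\tag{4.2}$$

If $y$ is regular, then $e(y)=0$. If $\dim P>0$, then $P$ lies in the support of the effective divisor $K_W-\pi^*K_Y$, by (F5). A divisor centred at $y$ and exceptional over $W$ then has log discrepancy $>2$. So every divisor satisfying (4.2) is a component of $P$, and $e(y)$ is finite.

**Proposition 4.3.** $\dim\mathcal C^0_y/\mathcal R_y\le e(y)$.

*Proof.* We may assume $\dim P>0$. Take any $m$ linearly independent functionals on $\mathcal C_y^0/\mathcal R_y$, and extend them to functionals $\lambda_1,\dots,\lambda_m$ on $\mathcal C_y/\mathcal R_y$. We must show $m\le e(y)$.

By Lemma 4.2 they are represented by $\mathbb Q$-divisors $L_1,\dots,L_m$ on $W_U$ for a common neighbourhood $U$. The threefold $U$ is terminal, but need not be $\mathbb Q$-factorial. Lemma 2.4 gives a small morphism $U'\to U$ with $U'$ terminal and $\mathbb Q$-factorial. Shrink $U$ so that this morphism is an isomorphism away from $u$, and so that the image of every exceptional divisor of $W_U\to U$ contains $u$. Let $\ell_1,\dots,\ell_s$ be the curves of $U'$ over $u$.

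*Claim 1: $m\le s$.* Otherwise some nontrivial combination $L$ of the $L_i$ has a transform $L'$ on $U'$ of degree zero on every $\ell_j$. Let $\lambda$ be the same combination of the $\lambda_i$.

Take a common resolution with maps $p$ to $W_U$ and $q$ to $U'$. The divisor $p^*L-q^*L'$ is exceptional over $U$ and numerically trivial over $W_U$. By the negativity lemma it equals $p^*G$, for a divisor $G$ on $W_U$ that is exceptional over $U$. Since $L'\equiv_U0$, the divisor $G$ also represents $\lambda$.

Let $E$ be an exceptional prime divisor of $W_U$ not contained in $P$. Its generic point lies over a point $\eta\in U$ of codimension two. Choose a function $t$ on $U$ vanishing at $u$ but not at $\eta$. Let $\Phi$ be the part of $\operatorname{div}(t|_E)$ lying over $u$. On $E$, the cycle $\Phi$ is orthogonal to every curve over $u$. Moreover $E$ is a connected component of $D\times_YU$ for some $\pi$-exceptional prime divisor $D$. Hence $\Phi\in\mathcal R_y$, and
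$$G\cdot\Phi=\lambda(\Phi)=0.$$

The scheme $E$ is flat over the normalization of $\overline{\{\eta\}}$, and $\Phi$ is a nonzero effective combination of fibres. So $G$ has degree zero on the generic fibre $E_\eta$. This holds for all exceptional curves over $\operatorname{Spec}\mathcal O_{U,\eta}$. Their intersection matrix is negative definite, so $G$ has no component lying over $\eta$.

Thus $G$ is supported in $P$, and $\lambda$ vanishes on $\mathcal C_y^0$. This contradicts the choice of the $\lambda_i$.

*Claim 2: $s\le e(y)$.* By (F4), $U'$ is regular at the generic point of $\ell_j$. Blowing up this point gives a divisor $E_j$ with centre $u$ on $U$ and $a(E_j,U,0)=2$. The $E_j$ are distinct, since their centres on $U'$ are distinct.

The pull-back to $U'$ of a prime divisor through $y$ has integer coefficients, because $U\to Y$ is étale and $U'\to U$ is small. Its support contains $\ell_j$. So its order along $E_j$ is at least one.

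Finally, the argument just before the proposition, applied to $W_U\to U$, shows that each $E_j$ is a component of $P$. As $W_U\to W$ is étale and is the identity on $P$, the $E_j$ give $s$ distinct divisors on $W$ satisfying (4.2). ∎

## 5. The branch inequality

Let $S=\sum_{j\in J}S_j$ be a reduced divisor on a threefold $Y$, and let $\widetilde S_j$ be the normalization of $S_j$. For a point $\xi\in Y$ of codimension two, let $m_j(\xi)$ be the number of points of $\widetilde S_j$ over $\xi$. Put $m_S(\xi)=\sum_{j\in J}m_j(\xi)$. Only finitely many $\xi$ have $m_S(\xi)>1$.

**Theorem 5.1.** *Let $f\colon Y\to X$ be a projective birational morphism of threefolds, with $Y$ terminal and $\mathbb Q$-factorial. For every reduced divisor $S=\sum_{j\in J}S_j$ on $Y$,*
$$\sum_{\xi\in S\ \mathrm{vertical}}(m_S(\xi)-1)\ \le\ \sum_{j\in J}r(\widetilde S_j/X)+\sum_{y\in S}e(y).$$
*Here $\xi$ and $y$ have codimension two and three in $Y$, respectively.*

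*Proof.* The left side is the dimension of the kernel of the push-forward
$$\bigoplus_j\mathcal C(\widetilde S_j/X)\to\mathcal C(Y/X).$$
Let $\mathcal K$ be the intersection of this kernel with $\bigoplus_j\operatorname{Rad}(\widetilde S_j/X)$. It has codimension at most $\sum_jr(\widetilde S_j/X)$ in the kernel. By Proposition 4.3 it suffices to construct, for a suitable log resolution, a linear injection
$$\mathcal K\to\bigoplus_{y\in S}\mathcal C^0_y/\mathcal R_y.\tag{5.1}$$

*The resolution.* Since $f$ is the blow-up of an ideal, there is an effective Cartier divisor $A$ on $Y$ with $-A$ ample over $X$. Let $\pi\colon W\to Y$ be a log resolution of $(Y,S+A)$. Consider the simple normal crossing divisor formed by the exceptional divisors and the strict transform of $\operatorname{Supp}(S+A)$. By (F5) and openness of ampleness, it satisfies the hypothesis of Lemma 3.1 over $X$.

Write $D_j$, for $j\in J$, for the strict transform of $S_j$, and $\sigma_j\colon D_j\to\widetilde S_j$ for the induced map. Write $D_k$, for $k\in K$, for the $\pi$-exceptional prime divisors.

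*The map.* Given $(\gamma_j)\in\mathcal K$, consider the cycle $\zeta_0=\sum_j\sigma_j^*\gamma_j$ on $W$. It satisfies $\pi_*\zeta_0=0$.

Let $\xi\in S$ be a vertical point. The components of $\zeta_0$ that dominate $\overline{\{\xi\}}$ define a zero-cycle of degree zero on $\pi^{-1}(\xi)$. Since $Y$ is regular at $\xi$, this fibre is either a point or a connected union of projective lines over finite extensions of $k(\xi)$. In the first case the zero-cycle is zero. In the second it is a $\mathbb Q$-combination of divisors of rational functions on these lines.

The lines are the generic fibres of certain $D_k$. These $D_k$ are projective surfaces over a point of $X$, because $\xi$ is vertical. We conclude that there are $\mathbb Q$-principal divisors $\beta_k$ on such $D_k$, with $\beta_k=0$ for the other $k\in K$, for which
$$\zeta=\sum_{j\in J}\sigma_j^*\gamma_j+\sum_{k\in K}\beta_k$$
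consists of curves contracted by $\pi$. Choose the $\beta_k$ on a basis of $\mathcal K$ and extend linearly. Write $\zeta=\sum_{y\in S}\zeta_y$ with $\zeta_y\in\mathcal C_y$.

Let $F$ be a prime divisor of $W$ lying over $y$. We have $F\cdot\beta_k=0$, since $\beta_k$ is principal. We have $F\cdot\sigma_j^*\gamma_j=0$, since $F|_{D_j}$ is $\sigma_j$-exceptional. Also $F$ is disjoint from $\zeta_{y'}$ for $y'\ne y$. Hence $\zeta_y\in\mathcal C_y^0$, and the classes of the $\zeta_y$ define (5.1).

*Injectivity.* Suppose all these classes vanish. Then $\zeta=\sum_{k\in K}\rho_k$ with $\rho_k\in\operatorname{Rad}(D_k/Y)$. So
$$\sum_{j\in J}\sigma_j^*\gamma_j+\sum_{k\in K}(\beta_k-\rho_k)=0.$$
Each summand has square zero on its own surface. Indeed $(\sigma_j^*\gamma_j)^2=\gamma_j^2=0$, the cycle $\beta_k$ is numerically trivial, and $\rho_k^2=0$. Lemma 3.1 gives $\sigma_j^*\gamma_j=0$, and so $\gamma_j=0$ for all $j$. ∎

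## 6. The difficulty

Fix $\theta\in(1,2]$. For $0\le b<1$ put
$$n(b)=\#\{k\ge1:\ 1+k(1-b)<\theta\}.$$
This function is non-decreasing. We have $n(b)\ge1$ exactly when $b>2-\theta$, and $n(b)\ge2$ implies $b>1/2$.

Let $Y\to X$ be a projective birational morphism of threefolds. Let $(Y,\Delta=\sum b_jS_j)$ be a $\mathbb Q$-factorial terminal pair, where $b_j=0$ is allowed. Then $Y$ itself is terminal. Put
$$n_j=n(b_j),\qquad J=\{j:n_j\ge1\},\qquad S=\sum_{j\in J}S_j.$$

Let $\mathcal V$ be the set of divisors $E$, exceptional over $Y$, with $a(E,Y,\Delta)<\theta$. Let $\nu(z)$ be the number of members of $\mathcal V$ whose centre has generic point $z$. Define
$$\delta=\sum_{\operatorname{codim}y=3}\nu(y)+\sum_{\operatorname{codim}\xi=2}\Big(\nu(\xi)-\sum_{j\in J}n_jm_j(\xi)\Big)+\sum_{j\in J}n_j\,r(\widetilde S_j/X).$$

Let $O\subset Y$ be an open set with complement of codimension at least two, on which $Y$ and the sum of all the $S_j$ are regular. By Lemma 2.1, the members of $\mathcal V$ centred at points of $O$ are exactly the first $n_j$ echoes of each $S_j$ at its codimension two points in $O$. So the terms indexed by points of $O$ vanish.

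Let $c_O(\widetilde S_j)$ be the number of codimension one points of $\widetilde S_j$ not lying over $O$. Then
$$\delta=\#\{E\in\mathcal V\text{ with centre in }Y\setminus O\}+\sum_{j\in J}n_j\big(r(\widetilde S_j/X)-c_O(\widetilde S_j)\big).\tag{6.1}$$
By Lemma 2.2, $\delta$ is a well-defined integer.

**Proposition 6.1.** *We have $\delta\ge-h$, where*
$$h=\sum_{\xi\in S\ \mathrm{horizontal}}(m_S(\xi)-1).$$

*Proof.* Let $y\in S_j$ with $j\in J$. A divisor satisfying (4.2) has $a(E,Y,\Delta)\le2-b_j<\theta$. So $\nu(y)\ge e(y)$ for every $y\in S$ of codimension three.

Next let $\xi\in S$ have codimension two. We claim that
$$\nu(\xi)-\sum_{j\in J}n_jm_j(\xi)\ge1-m_S(\xi).\tag{6.2}$$
By (F4), $Y$ is regular at $\xi$ and $\operatorname{mult}_\xi\Delta<1$. The blow-up of $\xi$ has log discrepancy $2-\operatorname{mult}_\xi\Delta<\theta$, so $\nu(\xi)\ge1$. This proves (6.2) if $n_j=1$ for every component of $S$ through $\xi$.

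Otherwise some $S_j$ through $\xi$ has $n_j\ge2$, so $b_j>1/2$. Then $S_j$ is regular at $\xi$, and every other component $S_l$ of $S$ through $\xi$ has $b_l<1/2$ and $n_l=1$. The first $n_j$ echoes of $S_j$ at $\xi$ belong to $\mathcal V$. Hence $\nu(\xi)\ge n_j$, which is (6.2) in this case.

Points outside $S$ contribute non-negatively to $\delta$, and $n_j\ge1$ for $j\in J$. Therefore
$$\delta\ge\sum_{y\in S}e(y)-\sum_{\xi\in S}(m_S(\xi)-1)+\sum_{j\in J}r(\widetilde S_j/X).$$
By Theorem 5.1 the right side is at least $-h$. ∎

## 7. Termination for klt pairs

A *terminal model* of a klt pair $(X,B)$ is a projective birational morphism $f\colon Y\to X$ from a $\mathbb Q$-factorial threefold that extracts exactly the exceptional divisors with $a(E,X,B)\le1$. If $K_Y+\Delta=f^*(K_X+B)$, then $(Y,\Delta)$ is a terminal pair.

**Proposition 7.1.** *There is no infinite sequence of flips*
$$(X_i,B_i)\to Z_i\leftarrow(X_{i+1},B_{i+1}),\qquad i\ge0,$$
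*over $T$ in which every $(X_i,B_i)$ is klt and has a terminal model.*

*Proof.* Suppose there is one. We freely discard finitely many initial flips.

Write $a_i(E)=a(E,X_i,B_i)$. The finite set of exceptional divisors with $a_i(E)\le1$ can only shrink as $i$ grows. So we may assume it is a fixed set $\mathcal A$.

Let $S_1,\dots,S_q$ be the members of $\mathcal A$ together with the components of $B_0$. Let $f_i\colon(Y_i,\Delta_i)\to(X_i,B_i)$ be terminal models, and write $\Delta_i=\sum_jb_{j,i}S_{j,i}$. The $Y_i$ are isomorphic in codimension one, and $b_{j,i+1}\le b_{j,i}$.

Let $\mathcal M$ be the finite set of numbers in $[0,2]$ that are non-negative integer combinations of the coefficients of $B_0$.

**Step 1. Eventually no flipped curve is the centre of a member of $\mathcal A$.**

We first find a finite set $\Lambda\subset\mathbb R$ with the following property. If a codimension two point $\eta\in X_i$ is the centre of a member of $\mathcal A$, then it is the centre of some $E\in\mathcal A$ with $a_i(E)\in\Lambda$.

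If $X_i$ is regular at $\eta$, then $\operatorname{mult}_\eta B_i\ge1$ by (F4). The blow-up of $\eta$ gives a member of $\mathcal A$ with log discrepancy in $2-\mathcal M$.

Otherwise let $E_1,\dots,E_s$ be the exceptional curves of the minimal resolution of $\operatorname{Spec}\mathcal O_{X_i,\eta}$. They belong to $\mathcal A$, so $s\le\#\mathcal A$. Their log discrepancies $x_l=a_i(E_l)$ lie in $[\epsilon,1]$, where $\epsilon=\min_{E\in\mathcal A}a_0(E)>0$.

Compute degrees on $E_l$ over the field $H^0(E_l,\mathcal O)$. Put $w_l=-\deg(E_l|_{E_l})$, and $d_{lk}=\deg(E_k|_{E_l})$ for $k\ne l$. Let $B'$ be the strict transform of $B_i$. Adjunction gives
$$2-2h^1(\mathcal O_{E_l})=x_lw_l+\sum_{k\ne l}(1-x_k)d_{lk}+\deg(B'|_{E_l}).\tag{7.1}$$
The right side is positive, so the left side is $2$. Hence $w_l\le2/\epsilon$ and $\deg(B'|_{E_l})\in\mathcal M$.

Negative definiteness gives $d_{lk}d_{kl}<w_lw_k$. The non-negative integers $d_{lk}$ and $d_{kl}$ vanish together, so they are bounded too. Thus (7.1) is one of finitely many invertible linear systems in the $x_l$. This gives $\Lambda$.

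If the generic point of a flipped curve in $X_{i+1}$ is such a point $\eta$, then $a_i(E)<a_{i+1}(E)\in\Lambda$ for some $E\in\mathcal A$, by (F2). This can happen for at most $\#\mathcal A\cdot\#\Lambda$ values of $i$. Discard them.

**Step 2. The threshold.**

By Step 1 and (F4), $X_{i+1}$ is regular at the generic point of every flipped curve. The multiplicity of $B_{i+1}$ there lies in $\mathcal M\cap[0,1)$. Every flip has a flipped curve, since otherwise $K_{X_i}+B_i$ would be a pull-back from $Z_i$.

Let $\mu$ be the largest multiplicity that occurs for infinitely many $i$. We may assume that no larger one occurs at all. Put $\theta=2-\mu$, and let $\mathcal V_i,\delta_i,h_i$ be the objects of §6 for $(Y_i,\Delta_i)\to X_i$.

By (F2), $\mathcal V_{i+1}\subset\mathcal V_i$. The blow-up of a flipped curve of multiplicity $\mu$ gives a divisor $E\notin\mathcal A$ with $a_i(E)<a_{i+1}(E)=\theta$. So
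$$\mathcal V_{i+1}\subsetneq\mathcal V_i\quad\text{for infinitely many }i.\tag{7.2}$$

The non-negative integers $n(b_{j,i})$ do not increase with $i$. We may assume that they are constants $n_j$. Then $J$ is also independent of $i$.

**Step 3. Let $C_{j,i}\subset X_i$ be the closed centre of $S_j$. We may assume that, for $j\in J$, no flipping curve lies in $C_{j,i}$ and no flipped curve lies in $C_{j,i+1}$.**

Suppose first that $S_j\in\mathcal A$. The assertion on flipped curves is Step 1. If $C_{j,i}$ is a flipping curve or a point of codimension three, its image in $Z_i$ is a point of codimension three. By Step 1, $C_{j,i+1}$ is then a point of codimension three too. So $C_{j,i}$ is a flipping curve for at most one $i$.

Suppose now that $S_j$ is a component of $B_0$. Its coefficient exceeds $2-\theta=\mu$, so it contains no flipped curve. Hence $C_{j,i+1}$ is finite and birational over its image in $Z_i$. We obtain projective birational morphisms of normalizations
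$$\widetilde C_{j,i}\to\widetilde C_{j,i+1},$$
which contract the curves lying over flipping curves.

Fix a resolution $\Sigma$ of $\widetilde C_{j,0}$. The curves contracted by $\Sigma\to\widetilde C_{j,i}$ have negative definite intersection matrix, so there are at most $\dim N^1(\Sigma/T)$ of them. Thus $C_{j,i}$ contains a flipping curve for only finitely many $i$.

**Step 4. We have $\delta_i-\delta_{i+1}=\#(\mathcal V_i\setminus\mathcal V_{i+1})$.**

Choose a common open set $O$ of $Y_i$ and $Y_{i+1}$ that is admissible in (6.1) for both. The members of $\mathcal V_i$ and $\mathcal V_{i+1}$ centred at points of $O$ are the same echoes, because the $n_j$ are constant. By (6.1), it remains to show for $j\in J$ that
$$r(\widetilde S_{j,i}/X_i)-c_O(\widetilde S_{j,i})=r(\widetilde S_{j,i+1}/X_{i+1})-c_O(\widetilde S_{j,i+1}).$$

Let $\Sigma$ be the normalized graph of $\widetilde S_{j,i}\dashrightarrow\widetilde S_{j,i+1}$ over $Z_i$. Both projections are isomorphisms over $O$. By (2.1), the two sides equal
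$$r(\Sigma/X_i)-c_O(\Sigma)\qquad\text{and}\qquad r(\Sigma/X_{i+1})-c_O(\Sigma).$$

By Step 3, both $C_{j,i}$ and $C_{j,i+1}$ are finite over $Z_i$. So the curves of $\Sigma$ that are vertical over $X_i$, over $Z_i$ and over $X_{i+1}$ are the same. Changing the residue fields over which degrees are taken only rescales orthogonal blocks of the intersection form. Hence the two ranks agree.

**Step 5. We have $h_{i+1}\le h_i$.**

Let $\xi\in S_{j,i+1}$ be horizontal, with $j\in J$, and put $\eta=f_{i+1}(\xi)\in C_{j,i+1}$. By Step 3, $\eta$ is not the generic point of a flipped curve. So its image in $Z_i$ has codimension two, and the flip is an isomorphism near $\eta$.

Over $\operatorname{Spec}\mathcal O_{X_{i+1},\eta}$, the models $Y_i$ and $Y_{i+1}$ are normal surfaces obtained from a common resolution by contracting the same curves. They are therefore isomorphic. So every term in the sum defining $h_{i+1}$ also occurs in $h_i$.

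**Conclusion.** By Proposition 6.1 and Step 5, $\delta_i\ge-h_0$ for all $i$. By Step 4 and (7.2), the integers $\delta_i$ never increase and drop infinitely often. This is a contradiction. ∎

**Corollary 7.2.** *Every klt threefold pair has a terminal model. Consequently every sequence of steps starting from a klt pair is finite.*

*Proof.* Let $W\to X$ be a log resolution as in (F1). Write the crepant boundary as $\Delta-N$, where $\Delta$ and $N$ are effective without common components and $\Delta$ has regular support. The pair $(W,\Delta)$ is terminal by Lemma 2.1. In particular every divisor with $a(E,X,B)\le1$ appears on $W$.

Run a $(K_W+\Delta)$-program over $X$. Since $K_W+\Delta\equiv_XN$, only components of $N$ are contracted. They have coefficient zero in $\Delta$, so by (F2) all the pairs in the program are terminal. They are $\mathbb Q$-factorial, and thus they are their own terminal models. The program terminates by Lemma 2.3 and Proposition 7.1, applied with $T=X$.

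By the negativity lemma, all of $N$ is contracted. The last model is therefore a terminal model of $(X,B)$. The second assertion follows from Lemma 2.3 and Proposition 7.1. ∎

## 8. Proof of Theorem B

*Dlt pairs.* Consider a program for a $\mathbb Q$-factorial dlt pair $(V,\Delta)$ over $T$. By Lemma 2.3 and (F6), it eventually consists of flips disjoint from $\lfloor\Delta\rfloor$. These are flips for the klt boundary $\Delta-\lfloor\Delta\rfloor$. By Corollary 7.2 the program terminates.

*Log canonical pairs.* Suppose that $(X_i,B_i)\to Z_i\leftarrow(X_{i+1},B_{i+1})$, for $i\ge0$, is an infinite sequence of steps with $(X_0,B_0)$ log canonical. By Lemma 2.3 we may assume that they are flips. We lift them to a dlt program in the usual way.

On a log resolution of $(X_0,B_0)$, take as boundary the strict transform of $B_0$ plus the reduced exceptional divisor, and run a program over $X_0$. It terminates by the dlt case. By the negativity lemma, its output $(V_0,\Delta_0)$ is a $\mathbb Q$-factorial dlt pair crepant over $(X_0,B_0)$.

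Suppose we have a $\mathbb Q$-factorial dlt pair $(V_i,\Delta_i)$, projective and crepant over $(X_i,B_i)$. Run a program for it over $Z_i$, with output $(V_{i+1},\Delta_{i+1})$. At least one step occurs, since $K_{V_i}+\Delta_i$ is not nef over $Z_i$.

On a common resolution, let $M,M',M^+$ be the pull-backs of $K_{X_i}+B_i$, of $K_{V_{i+1}}+\Delta_{i+1}$ and of $K_{X_{i+1}}+B_{i+1}$. Then
$$M=M'+G'=M^++G^+,$$
where $G'\ge0$ is exceptional over $V_{i+1}$ and $G^+\ge0$ is exceptional over $X_{i+1}$. Both $M'$ and $M^+$ are nef over $Z_i$. The negativity lemma over $V_{i+1}$ gives $G^+\ge G'$, and over $X_{i+1}$ it gives $G'\ge G^+$. So $M'=M^+$.

Since $K_{X_{i+1}}+B_{i+1}$ is ample over $Z_i$, every curve contracted to a point of $V_{i+1}$ is also contracted to a point of $X_{i+1}$. Hence $V_{i+1}\dashrightarrow X_{i+1}$ is a crepant morphism, and the construction continues.

The $Z_i$ are projective over $T$, so these programs concatenate to an infinite program for $(V_0,\Delta_0)$ over $T$. This contradicts the dlt case. Theorems B and A follow. ∎
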